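# The regularity radius of Delone sets is linear in the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb R^d$ be a Delone set with covering radius $R$. We prove that if all clusters of $X$ of radius $(10.5d+5)R$ are congruent, then $X$ is an orbit of a crystallographic group. This proves the Weak and Strong Conjectures of Dolbilin, Garber, Schulte and Senechal, and improves their conjectured bound $O(d\log d)R$ to the optimal order. We also prove that if all $2R$-clusters are congruent, then the order of their symmetry group is bounded in terms of $d$ alone.

## 1. Introduction

A *Delone set* of type $(r,R)$ is a set $X\subset\mathbb R^d$ with at most one point in each open ball of radius $r$ and at least one point in each closed ball of radius $R$. We write $B(x,\rho)$ for the closed ball and $\log$ for $\log_2$.

The *$\rho$-cluster* at $x\in X$ is $C_x(\rho)=X\cap B(x,\rho)$. Its group $S_x(\rho)$ consists of the isometries that fix $x$ and preserve $C_x(\rho)$. Let $N(\rho)$ be the number of classes of $\rho$-clusters under isometries taking centre to centre. The set $X$ is a *regular system* if its symmetry group is transitive on it. The *regularity radius* $\hat\rho_d$ is the least $\rho$ for which $N(\rho)=1$ forces regularity. Bounding it is the main problem of the local theory of crystals founded by Delone, Dolbilin, Shtogrin and Galiulin [DDSG].

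### Previous results

- It is known that $\hat\rho_2=4R$ and $6R\le\hat\rho_3\le10R$; see [DGLSS, DGSS].
- Baburin et al. [B+] proved the lower bound $2dR$ for any radius that works for all $r$.
- The best general upper bound is that of Dolbilin, Lagarias and Senechal [DLS]:
$$\hat\rho_d\le 2(d^2+1)\log(2R/r+2)\,R.$$
They also showed that at most $m$ classes of clusters, at a radius exceeding $m$ times this one, force at most $m$ orbits.
- Dolbilin, Garber, Schulte and Senechal [DGSS] conjectured the bounds $O(d^2\log d)R$ (*Weak Conjecture*) and $O(d\log d)R$ (*Strong Conjecture*), independently of $r$. They proved the first for special families.

To my knowledge, no bound independent of $r$ was known for any $d\ge4$. The case $d=4$ is posed explicitly in [DGSS, §5].

The same section poses two further problems. The *Group Order Problem* asks for a bound on $|S_x(2R)|$, independent of $R/r$, when $N(2R)=1$. Such a bound was known for $d\le3$, and the value $2^dd!$ is conjectured for large $d$. The *drop problem* asks to determine or bound $D_d$, the largest number of proper inclusions in $S_x(2R)\supseteq S_x(4R)\supseteq\cdots$ for a regular system. It is noted there that $D_d\ge d-2$.

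### New results

**Theorem 1.** *Let $m\ge1$ be an integer. If $N\big(((10.5d+7)m-2)R\big)\le m$, then the symmetry group of $X$ has at most $m$ orbits on $X$. In particular,*
$$\hat\rho_d\le(10.5\,d+5)R.$$
*Moreover, $D_d\le5.25\,d+0.5$.*

Thus both conjectures hold. The best radius independent of $r$ is $\Theta(d)R$, and $D_d=\Theta(d)$.

**Theorem 2.**

(a) *For every $d$ there is $h_d<\infty$ such that $|S_x(2R)|\le h_d$ for every Delone set in $\mathbb R^d$ with $N(2R)=1$.*

(b) *For all sufficiently large $d$, every Delone set in $\mathbb R^d$ has a point $x$ with $|S_x(6R)|\le2^dd!$.*

Part (b) is sharp for $\mathbb Z^d$. The constant in (a) is not explicit, and I do not prove the conjectured value $2^dd!$ at radius $2R$.

### Method

The starting point is Quast's pinching theorem for extrinsically homogeneous submanifolds [Q], which builds on work of Katsuda and Strübing. Quast takes a limit of counterexamples and constructs ambient isometries of the limit by transport. The limit is then homogeneous, and therefore smooth.

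Section 6 applies this idea to Delone sets with $r/R\to0$ and proves Theorem 2(a). The limit is a union of extrinsically homogeneous submanifolds. The rotation axes that survive in the limit contradict Brouwer's fixed point theorem.

Sections 2 and 3 give a quantitative form of this obstruction at radius $6R$. They use a localized version of the commutator argument of Bieberbach and Frobenius. Section 4 bounds subgroup chains, and Section 5 transports local isometries to global ones. Section 4 uses published consequences of the classification of finite simple groups. Theorem 2(a) and the Weak Conjecture do not depend on them.

We use two standard facts [DDSG, DGSS]. Each $C_x(2R)$ affinely spans $\mathbb R^d$, so $S_x(2R)$ is finite. Any two points of $X$ are joined by a chain in $X$ with steps of length at most $2R$.

## 2. Small local symmetries commute

For an isometry $g$ with linear part $L$, put $\lambda(g)=\|L-I\|$, using the operator norm. Call $g$ *small* if $0<\lambda(g)<1/2$.

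**Lemma 3.** *Let $X$ be a locally finite subset of a Euclidean space $E$. Let $x,y\in X$, and suppose that $C_x(s)$ affinely spans $E$. Let $0\le\varepsilon<1/2$ and*
$$\rho\ge s+\frac{|x-y|}{1-\varepsilon}.$$
*If $a\in S_x(\rho)$ and $b\in S_y(\rho)$ satisfy $\lambda(a),\lambda(b)\le\varepsilon$, then $ab=ba$.*

*Proof.* Take $x=0$, so that $a$ is linear. Put $\tau(g)=|g(0)|=|g^{-1}(0)|$. Define $c_0=b$ and $c_{k+1}=ac_ka^{-1}c_k^{-1}$.

The identity $aL-La=(a-I)(L-I)-(L-I)(a-I)$ gives $\lambda(c_{k+1})\le2\varepsilon\lambda(c_k)$. With $q=c_k^{-1}(0)$ we have
$$\tau(c_{k+1})=|c_ka^{-1}q-c_kq|=|a^{-1}q-q|\le\varepsilon\tau(c_k).$$
Since $b$ fixes $y$, it follows that $\tau(c_k)\le\varepsilon^{k+1}|y|$. Hence $c_k\to\mathrm{id}$.

Put $t_0=\rho-|y|$ and $t_{k+1}=t_k-\tau(c_k)$. Then $t_k\ge s$ and $t_k+\tau(c_k)\le\rho$ for all $k$. We claim that
$$p\in X\iff c_kp\in X\qquad(|p|\le t_k).$$
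This is clear for $k=0$. Suppose it holds for $k$. Let $|p|\le t_{k+1}$ and $q=c_k^{-1}p$. Then $|q|\le t_k$ and $|c_ka^{-1}q|\le\rho$. Therefore membership in $X$ is equivalent for consecutive points of the list
$$p,\quad q,\quad a^{-1}q,\quad c_ka^{-1}q,\quad ac_ka^{-1}q=c_{k+1}p.$$
This proves the claim.

Every $c_k$ thus maps $C_0(s)$ into $X$. By local finiteness, $c_k$ fixes $C_0(s)$ pointwise for large $k$, and then $c_k=\mathrm{id}$.

It remains to show that if $a$ commutes with $c_{k+1}$, then it commutes with $c_k$. Under this assumption $a$ commutes with $a'=c_kac_k^{-1}$. Let $L$ be the linear part of $c_k$. The matrices $a$ and $LaL^{-1}$ have a common complex eigenbasis. If their eigenvalues on a basis vector $e$ differed, then $e$ and $L^{-1}e$ would lie in different eigenspaces of $a$. They would be orthogonal, contradicting $\|L-I\|<1/2$.

So $a'a^{-1}$ is a translation. Since $a$ and $a'$ commute and have finite order, this translation is trivial. Thus $a'=a$. ∎

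## 3. Some point has no small symmetry

We use the following consequence of Brouwer's theorem.

**(B)** *If $\Phi:B(0,c+1)\to\mathbb R^d$ is continuous and $|\Phi(v)-v|\le c$ for all $v$, then its image contains $B(0,1)$.*

Indeed, for $|w|\le1$ the map $v\mapsto w+v-\Phi(v)$ sends $B(0,c+1)$ to itself and has a fixed point.

**Proposition 4.** *Let $X$ be a Delone set of type $(r,R)$, and let $Y\subseteq X$ meet every closed ball of radius $D$. Then $S_y(4D+2R)$ has no small element for some $y\in Y$.*

*Proof.* Suppose that each of these groups contains a small element $a_y$. Its fixed set $F_y$ is a proper affine subspace through $y$. The orthogonal projection $\pi_y$ onto $F_y$ is the average of the powers of $a_y$.

Put $c=2D\sqrt d$ and $Y_0=Y\cap B(0,c+1+D)$. This set is finite, so $\varepsilon=\max_{y\in Y_0}\lambda(a_y)<1/2$. Put $D'=2D(1-\varepsilon)$, so that $D<D'<2D$. By Lemma 3 with $s=2R$, the maps $\pi_x$ and $\pi_y$ commute whenever $x,y\in Y_0$ and $|x-y|\le2D'$.

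Choose continuous functions $\varphi_y:\mathbb R^d\to[0,1]$ equal to $1$ on $B(y,D)$ and to $0$ outside $B(y,D')$. Fix an order on $Y_0$. For $v\in B(0,c+1)$ define
$$\Phi(v)=\Big(\prod_{y\in Y_0}\big[(1-\varphi_y(v))\,\mathrm{id}+\varphi_y(v)\,\pi_y\big]\Big)(v),\tag{1}$$
where the product is composition of affine maps. The map $\Phi$ is continuous.

Fix $v$, and call $y$ *active* if $\varphi_y(v)>0$. The active projections commute, and at least one factor in (1) equals some $\pi_y$. Hence $\Phi(v)\in F_y$ for that $y$.

The active projections have a common fixed point, namely any point in the image of their product. Take it as the origin of orthonormal coordinates that diagonalize all of them. The product in (1) multiplies each coordinate $v_i$ by a number in $[0,1]$. It changes $v_i$ only if some active $\pi_y$ annihilates that coordinate. In that case
$$|v_i|\le|v-\pi_yv|\le|v-y|\le2D.$$
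Hence $|\Phi(v)-v|\le c$.

By (B), finitely many proper affine subspaces cover a ball, which is impossible. ∎

## 4. Finite groups without small elements

Let $\ell(G)$ be the largest number of proper inclusions in a chain of subgroups of a finite group $G$. It is monotone under inclusion. It satisfies $\ell(G)\le\log|G|$, and $\ell(G)=\ell(K)+\ell(G/K)$ for normal $K$.

A complex linear group is *primitive* if it permutes the summands of no nontrivial direct sum decomposition. Such a group is irreducible. By Clifford's theorem its normal subgroups act isotypically, so its abelian normal subgroups are scalar.

We use the following published results.

**(G1)** [CST] $\ell(\mathrm{Sym}_k)\le\frac32(k-1)$.

**(G2)** [C2, Theorem A] If $P\le GL_n(\mathbb C)$ is finite and primitive, then $|P/Z(P)|\le(n+1)!$, except for $n=2,3,\dots,9,12$. In these cases the bounds are, respectively,
$$60,\ 360,\ 25920,\ 25920,\ 6531840,\ 1451520,\ 348364800,\ 4199040,\ 448345497600.$$

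**(G3)** [C1] There is an absolute constant $c_0$ such that every finite subgroup of $GL_n(\mathbb C)$ has an abelian normal subgroup of index at most $c_0(n+1)!$.

**(G4)** Let $T$ be a nonabelian finite simple group with a nontrivial complex projective representation of degree $\nu$. The following are weak forms of the standard order formulas and minimal degree bounds; see [LS], [KL, §§5.1, 5.3] and [At].

- If $T=\mathrm{Alt}_k$ with $k\ge9$, then $k\le\nu+2$.
- Suppose $T$ is of Lie type, with ambient algebraic group of rank $w$ and field parameter $q\ge2$. (For Suzuki and Ree groups, the field has $q^2$ elements.) Then $|\mathrm{Aut}\,T|\le q^{4w^2}$ and $q^w\le5\nu$. The factor $5$ accommodates the exceptions in [KL, Table 5.3.A], such as $PSL_3(4)$ and $PSU_4(3)$.
- If $T$ is sporadic or the Tits group, then either $\nu\ge5$ and $|\mathrm{Aut}\,T|<2^{86}$, or $\nu>200$ and $|\mathrm{Aut}\,T|<2^{180}$.

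For $\mathrm{Alt}_5,\dots,\mathrm{Alt}_8$ we have $|\mathrm{Aut}\,T|\le8!$ and $\nu\ge2$. So in every case (G1) and (G4) give
$$\ell(\mathrm{Aut}\,T)\le\max\{2\nu,\ 4\log^2(5\nu)\}.\tag{2}$$

**Lemma 5.** *If $P\le GL_n(\mathbb C)$ is finite and primitive with centre $Z$, then $\ell(P/Z)\le5(n-1)$.*

*Proof.* The case $n=1$ is trivial. For $2\le n\le63$, (G2) gives $|P/Z|\le2^{5(n-1)}$. The exceptional values are checked directly. For $(n+1)!$, log-convexity reduces the check to $3!<2^5$ and $64!<2^{310}$.

Let $n\ge64$. Let $F$ be the Fitting subgroup of $P$. Let $Q_1,\dots,Q_t$ be the components of $P$, with simple quotients $T_1,\dots,T_t$. The generalized Fitting subgroup $F^*=FQ_1\cdots Q_t$ is a central product and contains its centralizer. That centralizer is abelian and normal, hence equals $Z$. So $P/Z$ acts faithfully on $F^*$.

Since $F^*$ acts isotypically, an irreducible constituent of $\mathbb C^n$ is faithful for $F^*$. It is a tensor product of irreducible representations of $F,Q_1,\dots,Q_t$. Their degrees $e,\nu_1,\dots,\nu_t$ satisfy $\nu_j\ge2$ and $e\prod\nu_j\le n$.

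We have $Z(F)=Z$. Also $F$ has class at most $2$: otherwise the penultimate nontrivial term of its lower central series would be abelian, normal in $P$ and noncentral. So each element of $F\setminus Z$ is conjugate to a nontrivial scalar multiple of itself. The character of degree $e$ therefore vanishes off $Z$, and $|F/Z|=e^2$.

The group $F/Z$ is generated by at most $2\log e$ elements, and $|\mathrm{Hom}(F/Z,Z)|\le e^2$. Hence at most $(e^2)^{2\log e+1}$ automorphisms of $F$ fix $Z$ pointwise. They form a group of length at most $4\log^2(5e)$, which is trivial if $e=1$.

The group $\mathrm{Aut}(Q_1\cdots Q_t)$ embeds in $\mathrm{Aut}(\prod T_j)$. The latter is an extension of $\prod\mathrm{Aut}\,T_j$ by a subgroup of $\mathrm{Sym}_t$. Put
$$f(\nu)=\max\{2\nu,4\log^2(5\nu)\}+\tfrac32.$$
By (G1) and (2), $\ell(P/Z)\le\sum f(\nu)$. Here $\nu$ runs over $\nu_1,\dots,\nu_t$, and also over $e$ if $e>1$.

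Let $\kappa=5(n-1)/\log n\ge52.5$. We claim that $f(\nu)\le\kappa\log\nu$ for $2\le\nu\le n$. For $\nu\le64$, this holds because $f$ is convex in $\log\nu$, $f(2)<46$ and $f(64)<279$. For $\nu\ge64$, it holds because $f(\nu)\le5(\nu-1)$ and $(\nu-1)/\log\nu$ is increasing. Summing gives $\ell(P/Z)\le\kappa\log n=5(n-1)$. ∎

**Proposition 6.** *Let $G\le O(d)$ be finite and have no small element.*

(a) $\ell(G)\le5.25\,d-1.5$.

(b) *If $d$ is sufficiently large, then $|G|\le2^dd!$.*

*Proof.* We use the usual reduction to primitive blocks, as in [C1].

(a) Choose a decomposition $\mathbb C^d=V_1\oplus\dots\oplus V_k$ into nonzero subspaces permuted by $G$, with $k$ maximal. The stabilizer of $V_i$ induces a primitive group $P_i$ on it, since otherwise the decomposition could be refined.

Let $K$ be the kernel of the permutation action. Let $A\le K$ consist of the elements that are scalar on each $V_i$. Then $K/A$ embeds in $\prod P_i/Z(P_i)$.

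Divide the unit circle into $13$ equal arcs, each of length less than $1/2$. If two distinct elements of $A$ had their $i$-th scalars in the same arc for every $i$, their quotient would be small. So $|A|\le13^k$. By Lemma 5 and (G1),
$$\ell(G)\le k\log13+5(d-k)+\tfrac32(k-1)\le5.25\,d-1.5.$$

(b) Now choose an orthogonal decomposition $\mathbb R^d=\bigoplus V_i$ permuted by $G$, with as many nonzero summands as possible. Define $P_i$ and $K$ as before. Let $k_n$ be the number of summands of dimension $n$.

Choose abelian normal subgroups $A_i\le P_i$ by (G3), with $A_i=P_i$ if $\dim V_i=1$. By maximality, $V_i$ is isotypic as a real $A_i$-module. Hence there is a character $\chi_i$ with $\|a-I\|=|\chi_i(a)-1|$ for $a\in A_i$.

Apply the pigeonhole argument to $K\cap\prod A_i$, using just the two signs for each one-dimensional summand. This gives
$$|G|\le2^{k_1}k_1!\prod_{n\ge2}k_n!\,\big(13c_0(n+1)!\big)^{k_n}.$$

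For all but finitely many pairs $n\ge2$, $k\ge1$, we have
$$k!\,(13c_0(n+1)!)^k\le(3/2)^{nk}(nk)!.$$
For large $n$ this follows from $k!(n!)^k\le(nk)!$. For each remaining $n$ it holds for large $k$.

Put $u=d-k_1$. Then $|G|\le C\,2^{k_1}k_1!\,(3/2)^uu!$ for an absolute constant $C$, that is,
$$\frac{|G|}{2^dd!}\le C\,(3/4)^u\binom du^{-1}.$$
For large $d$ this is at most $1$ whenever $1\le u\le d$. If $u=0$, the first bound on $|G|$ already gives the result. ∎

*Remark.* The elements of $G$ are $1/2$-separated in the unit ball of a normed space of dimension $d^2$, so $|G|\le5^{d^2}$. Using only this bound below gives $\hat\rho_d=O(d^2)R$, without the classification.

## 5. Proofs of Theorems 1 and 2(b)

The next lemma is the classical local criterion [DDSG, DLS]. It is the discrete counterpart of constructing isometries by parallel transport.

**Lemma 7.** *Suppose that $N(t)=N(t+2R)<\infty$ and $S_x(t)=S_x(t+2R)$ for all $x\in X$. Then the symmetry group of $X$ has $N(t)$ orbits on $X$.*

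*Proof.* Let $g$ map $x$ to $x'$ and $C_x(t)$ onto $C_{x'}(t)$. Since $N(t)=N(t+2R)$, some isometry $h$ does the same at radius $t+2R$. Then $h^{-1}g\in S_x(t)=S_x(t+2R)$, so $g$ also matches the larger clusters.

Consequently $g$ maps $C_y(t)$ onto $C_{gy}(t)$ for every $y\in C_x(2R)$. Iterating along chains gives $gX\subseteq X$. The same applies to $g^{-1}$, so $gX=X$. ∎

**Proof of Theorem 1.** Put
$$l=\lfloor5.25d-1.5\rfloor,\qquad J=m(l+1),\qquad t_j=(8m-2+2j)R.$$
Then $t_J\le((10.5d+7)m-2)R$, so $N(t_J)\le m$.

We first show that no $S_x(t_0)$ has a small element. Choose $i<m$ with $N(t_i)=N(t_{i+1})$, and call the class of $C_x(t_i)$ the *type* of $x$. The type of $x$ determines the class of $C_x(t_{i+1})$, and hence the set of types occurring in $C_x(2R)$.

Join two types if they occur at distance at most $2R$. This graph is connected and has at most $m$ vertices. Every path in it lifts to a chain in $X$ starting at any point of the initial type. So the points of any given type meet every closed ball of radius $D=(2m-1)R$.

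Since $4D+2R=t_0$, Proposition 4 gives a point $y$ of that type for which $S_y(t_0)$ has no small element. The same then holds for all points of that type.

Now choose representatives $x$ of the classes of $t_J$-clusters. There are at most $m$ of them. By Proposition 6(a), each chain $S_x(t_0)\supseteq\dots\supseteq S_x(t_J)$ has at most $l$ proper inclusions. The sequence $N(t_0),\dots,N(t_J)$ increases at most $m-1$ times. Since $ml+m-1<J$, at some step neither $N$ nor any of the groups changes. Lemma 7 applies at that step.

For a regular system, take $m=1$. Then $\ell(S_x(6R))\le l$, so $D_d\le l+2$. ∎

**Proof of Theorem 2(b).** Apply Proposition 4 with $Y=X$ and $D=R$, and then Proposition 6(b). ∎

## 6. Proof of Theorem 2(a)

Normalize $R=1$. Suppose there are Delone sets $X_n\ni0$ in $\mathbb R^d$, each with $N(2)=1$, whose groups $S_0(2)$ have orders tending to infinity. We pass to subsequences freely.

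By compactness of $O(d)$, these groups contain elements $a_n\ne I$ with $a_n\to I$. Write $a_n=\exp(\theta_n\xi_n)$, where $\xi_n$ is skew-symmetric of norm $1$ and $\theta_n\to0^+$. We may assume $\xi_n\to\xi\ne0$. Then
$$a_n^{\lfloor t/\theta_n\rfloor}\to e^{t\xi}\qquad(t\in\mathbb R).$$

We may also assume that $X_n$ converges to a closed set $X$ in the Kuratowski sense. That is, each point of $X$ is a limit of points $x_n\in X_n$, and every accumulation point of any sequence $x_n\in X_n$ lies in $X$. The set $X$ meets every closed unit ball.

Let $U$ be the open ball of radius $2$ about $0$. Let $\mathcal P$ be the set of isometries $g$ such that
$$p\in X\iff gp\in X\qquad(p\in U).$$
Because $U$ is open and $X$ is closed, $\mathcal P$ is closed. It contains every limit of isometries that map the $2$-cluster of $X_n$ at $0$ onto a $2$-cluster of $X_n$, centre to centre. In particular $e^{t\xi}\in\mathcal P$.

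Fix a countable dense set $\Sigma\subseteq X$. For $x\in\Sigma$ choose $x_n\in X_n$ tending to $x$, and congruences $g_{n,x}$ from the $2$-cluster of $X_n$ at $0$ to the one at $x_n$. By a diagonal argument, $g_{n,x}\to g_x\in\mathcal P$ for all $x\in\Sigma$. Since $\mathcal P$ is closed, we can also choose $g_x\in\mathcal P$ with $g_x0=x$ for every other $x\in X$.

Let $\xi_x$ be the Killing field with flow $g_xe^{t\xi}g_x^{-1}$. Its zero set $F_x$ is an affine subspace through $x$ of codimension at least $2$.

### Step 1. The components of $X$ are extrinsically homogeneous analytic submanifolds

We adapt Cartan's proof of the closed subgroup theorem. Let $\mathfrak g$ be the set of Killing fields for which every integral arc that lies in $U$ and meets $X$ is contained in $X$. It is closed under scalar multiplication and contains $\xi$.

Call a sequence of isometries $k_j\to\mathrm{id}$ *admissible* if, for every compact $K\subset U$ and all large $j$, we have $p\in X\iff k_jp\in X$ for $p\in K$. Admissible sequences form a group under termwise composition. If $\eta_j\in\mathfrak g$ and $\eta_j\to0$, then $(e^{\eta_j})$ is admissible. Conversely:

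$(*)$ *If $(e^{\zeta_j})$ is admissible, $s_j\to0^+$ and $\zeta_j/s_j\to\zeta$, then $\zeta\in\mathfrak g$.*

Indeed, the iterates of $e^{\pm\zeta_j}$ approximate any compact integral arc of $\zeta$ in $U$, and $X$ is closed.

Apply $(*)$ to the product of $e^{\eta/j}$ and $e^{\eta'/j}$ with $s_j=1/j$, and to their commutator with $s_j=1/j^2$. This shows that $\mathfrak g$ is a Lie algebra. Let $H$ be the corresponding connected group. Let $\mathfrak m$ be a linear complement of $\mathfrak g$ in the space of Killing fields.

Let $p_j\in X$ tend to $0$. Along a subsequence, $g_{p_j}\to g\in\mathcal P$ with $g0=0$. Then $k_j=g_{p_j}g^{-1}$ lies in $\mathcal P$, tends to the identity, and maps $0$ to $p_j$. Write $k_j=e^{\eta_j}e^{\zeta_j}$ with $\eta_j\in\mathfrak g$ and $\zeta_j\in\mathfrak m$, both tending to $0$.

The sequence $(e^{\zeta_j})$ is admissible. If $\zeta_j\ne0$ infinitely often, then $(*)$ gives a unit vector in $\mathfrak g\cap\mathfrak m$, which is impossible. Hence $p_j=e^{\eta_j}0$ for large $j$ in the subsequence.

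So for every sufficiently small neighbourhood $V$ of $0$ in $\mathfrak g$, the set $\exp(V)0$ is a neighbourhood of $0$ in $X$. The orbit map of $H$ is analytic and has constant rank. Thus $X$ is an embedded analytic submanifold near $0$, and, using $g_x$, near every point. Its components are closed and form a locally finite family.

Two connected analytic submanifolds that are closed in $\mathbb R^d$ and coincide near a common point are equal. Write $M_x$ for the component of $x$. We obtain:

- $g_xM_0=M_x$, so all components are congruent.
- The group $H_x=g_xHg_x^{-1}$ preserves every component at distance less than $2$ from $x$. It contains the flow of $\xi_x$, and $H_xx$ is a neighbourhood of $x$ in $X$.

In particular, the symmetry group of each component has open orbits on it, and so is transitive on it.

### Step 2. $M_x\subseteq F_x$ for every $x\in X$

Put $\sigma=1/(2d+2)$. Consider the affine hulls of $X_n\cap B(0,\frac12+j\sigma)$ for $j=0,\dots,d+1$. Two consecutive ones coincide. Call this subspace $E_n$, and call the smaller of the two radii $s_n$.

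Let $x,y\in\Sigma$ have norm less than $1/10$. The isometry $a_{n,x}=g_{n,x}a_ng_{n,x}^{-1}$ preserves the $2$-cluster of $X_n$ at $x_n$ and tends to the identity. For large $n$ it maps $X_n\cap B(0,s_n)$ into $X_n\cap B(0,s_n+\sigma)$, so it preserves $E_n$. The same holds for $a_{n,y}$.

Apply Lemma 3 to $X_n\cap E_n$ in $E_n$, with $s=1.1$ and $\rho=2$. It shows that $a_{n,x}$ and $a_{n,y}$ commute on $E_n$. Taking powers and limits, the flows of $\xi_x$ and $\xi_y$ commute at every point of $X$ of norm less than $1/2$. They therefore commute on the affine hull of these points. By analyticity, that hull contains $E=\operatorname{aff}M_0$.

Now restrict to $x\in\Sigma\cap M_0$ with $|x|<1/10$. These flows preserve $E$, commute on it, and each has a fixed point in it.

They have a common fixed point in $E$. Indeed, a nonempty intersection of some of their fixed sets is an affine subspace invariant under any further flow. The point of this subspace nearest to a fixed point of that flow is again fixed. So all finite intersections are nonempty, and one of least dimension is the full intersection.

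With a common fixed point as origin, the fields are commuting skew-symmetric operators on $E$. By simultaneous diagonalization over $\mathbb C$, they have only finitely many different kernels $F_x\cap E$.

Since $x\in F_x$, these kernels cover a dense subset of a neighbourhood of $0$ in $M_0$. Being closed and finite in number, one of them contains a nonempty open subset of $M_0$. By analyticity it contains $M_0$. So some $\xi_x$ with $x\in M_0$ vanishes on $M_0$. Conjugating by $g_zg_x^{-1}$ shows that $\xi_z$ vanishes on $M_z$ for every $z\in X$.

### Step 3. Axes of the components

Let $M$ be a component. Write its closed convex hull as $Z_M+K$, where $Z_M$ is a linear subspace and $K\subset Z_M^\perp$ is closed, convex and contains no line.

We claim that $K$ is compact. Its recession cone is pointed, so some linear functional $u$ is positive on all nonzero vectors of that cone. By averaging, we may take $u$ invariant under the orthogonal maps of $Z_M^\perp$ that preserve the cone. The sublevel sets of $u$ on $K$ are compact.

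An isometry of $Z_M^\perp$ preserving $K$ changes $u$ by a constant. This constant is zero, because the minimum of $u$ on $K$ is preserved. Since $M$ is homogeneous, its projection to $Z_M^\perp$ lies in one level set and is bounded. This proves the claim.

Define the *axis* $A_M=Z_M+o$, where $o\in K$ is the circumcentre of $K$. Every symmetry of $M$ preserves $A_M$. Since the components are congruent, there is one constant $b$ such that each component lies within distance $b$ of its axis. By Step 2, $A_M\subseteq F_x$ for $x\in M$, so $\dim A_M\le d-2$.

We next show:
$$x\in M,\quad\operatorname{dist}(x,M')<2\quad\Longrightarrow\quad Z_M=Z_{M'}\ \text{ and }\ A_{M'}\subseteq F_x.\tag{3}$$

The set of $z\in M$ with $\operatorname{dist}(z,M')=\operatorname{dist}(x,M')$ is closed. It is also open, by the properties of $H_z$. So $M$ lies within distance $2$ of $M'$, which gives $Z_M\subseteq Z_{M'}$. By symmetry, equality holds.

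The flow of $\xi_x$ preserves $M'$, and hence $A_{M'}$. So on $A_{M'}$ the values of $\xi_x$ lie in $Z_{M'}=Z_M$, which is parallel to $F_x$. By skew-symmetry, all values of $\xi_x$ are orthogonal to $F_x$. Thus $\xi_x$ vanishes on $A_{M'}$, proving (3).

### Step 4. The contradiction

Put $c=2(b+2)$ and $\Omega=B(0,c+1)$. Let $M^1,\dots,M^q$ be the components within distance $2$ of $\Omega$. Let $A_i$ be their axes, and $\pi_i$ the orthogonal projections onto them.

By compactness and finiteness, there is $\delta\in(0,1)$ with the following property. If some of these components all lie at distance at most $1+\delta$ from one point of $\Omega$, then they all meet a single closed unit ball.

Choose continuous $\varphi_i:\Omega\to[0,1]$ equal to $1$ where $\operatorname{dist}(\cdot,M^i)\le1$ and to $0$ where this distance is at least $1+\delta$. Define $\Phi:\Omega\to\mathbb R^d$ as in (1), using these $\varphi_i$ and $\pi_i$ in a fixed order.

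Fix $v\in\Omega$ and put $I=\{i:\varphi_i(v)>0\}$. Some $\varphi_i(v)$ equals $1$, and $|\pi_iv-v|\le b+2$ for all $i\in I$.

*Case $|I|\le2$.* The factors are $1$-Lipschitz, so $|\Phi(v)-v|\le c$. Moreover, for some $i,j$ the point $\Phi(v)$ lies in
$$\{(1-t)p+t\pi_jp:\ p\in A_i,\ 0\le t\le1\}.$$
This set has measure zero, because $\dim A_i+1<d$.

*Case $|I|\ge3$.* Choose points $p_i\in M^i$, for $i\in I$, in one closed unit ball. They are distinct. Two of them are at distance less than $2$ unless they are antipodal, and each has at most one antipode. So the graph of pairs at distance less than $2$ is connected.

By (3), the axes $A_i$ with $i\in I$ are translates of one another. For fixed $i\in I$, all but at most one of them lie in $F_{p_i}$, which has codimension at least $2$. Hence they all lie in a hyperplane, which can be chosen to depend only on $I$.

Since these axes are parallel, $\pi_i\pi_j=\pi_i$ for $i,j\in I$. As some $\varphi_i(v)$ equals $1$, the point $\Phi(v)$ is a convex combination of the points $\pi_iv$, $i\in I$. So it lies in that hyperplane, and $|\Phi(v)-v|\le c$.

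Thus $\Phi$ moves each point by at most $c$, and its image lies in a finite union of null sets. This contradicts (B) and proves Theorem 2(a). ∎
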